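# Harmonic quasi-isometric maps beyond pinched curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benoist and Hulin proved that a quasi-isometric map between pinched Hadamard manifolds is within bounded distance of a unique harmonic map. We show that two of their four curvature bounds suffice: the negative upper bound on the target, and a lower bound on either one of the two manifolds. An explicit three-dimensional example shows that the two lower bounds cannot both be dropped. For pinched targets we replace all curvature assumptions on the source by a mild heat kernel bound. We then prove that a coarse embedding with volume control is within bounded distance of a harmonic map if and only if the source has a spectral gap.

## 1. Introduction

Manifolds are smooth, connected, complete and of dimension at least 2. A *Hadamard manifold* is simply connected with sectional curvature $K\le0$. It is *pinched* if $-b^2\le K\le -a^2<0$. Two maps $f,h:X\to Y$ are *close* if $\sup_x d(f(x),h(x))<\infty$.

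A map $f$ is *coarse Lipschitz* if $d(fx,fx')\le L(d(x,x')+1)$ for some $L$. Such a map is *quasi-isometric* if also $d(x,x')\le L(d(fx,fx')+1)$. It is a *weakly coarse embedding* if there are $c_0,C_0>0$ such that $d(fx,fx')\le c_0$ implies $d(x,x')\le C_0$. Quasi-isometric maps and coarse embeddings are weakly coarse embeddings.

### Previous results

Markovic [M] solved the Schoen conjecture, and his result was extended in [LM, BH1]. Benoist and Hulin [BH2] then proved that every quasi-isometric map, and even every weakly coarse embedding, between pinched Hadamard manifolds is close to a unique harmonic map. The strongest later extensions that I know are the following.

* Sidler and Wenger [SW] prove existence for quasi-isometric maps from a pinched Hadamard manifold to a proper Gromov hyperbolic CAT(0) space.
* Benoist and Hulin [BH3] prove existence and uniqueness when the source is a noncompact convex cocompact quotient of a pinched Hadamard manifold, the target is pinched, and the map is locally quasi-isometric at infinity.
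* Tošić [T] proves existence for "non-collapsing" maps between pinched Hadamard manifolds.
* Riestenberg and Smillie [RS] prove existence for "stable" maps from a manifold with Ricci curvature bounded below to a proper CAT(0) space. They prove uniqueness when the source is cocompact and the target is a symmetric space. They verify stability for quasi-isometric maps between rank one symmetric spaces and for certain maps into higher rank.

All these results need a lower curvature bound on the source. Except for the criterion of [RS], they need its curvature to be negatively pinched.

### New results

**Theorem A.** *Let $X,Y$ be Hadamard manifolds with $K_Y\le -a^2<0$. Suppose that at least one of $X,Y$ has sectional curvature bounded below. Then every quasi-isometric map $X\to Y$ is close to a unique harmonic map.*

The bound $K_Y\le -a^2$ cannot be relaxed to $K_Y\le0$. By the maximum principle, the map $x\mapsto(x,d(o,x))$ from $\mathbb H^2$ to $\mathbb H^2\times\mathbb R$ is close to no harmonic map. The other hypothesis cannot be dropped either.

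**Theorem B.** *There are three-dimensional Hadamard manifolds $X,Y$ with $K\le-1$ and a quasi-isometric diffeomorphism $X\to Y$ that is close to no harmonic map.*

Theorem A comes from results on much more general sources. Let $p_t$ be the heat kernel of $X$, and let
$$\lambda_0(X)=\inf_{0\ne\varphi\in C_c^\infty(X)}\|\nabla\varphi\|_2^2/\|\varphi\|_2^2 .$$
Consider the condition

**(H)** there are $C>0$ and $\nu\ge\alpha>\frac12$ such that $p_t(x,x)\le C\max(t^{-\nu},t^{-\alpha})$ for all $x\in X$ and $t>0$.

It holds in each of the following cases.

1. $X$ is any Hadamard manifold [G2].
2. The Ricci curvature of $X$ is bounded below, $\inf_x\operatorname{vol}B(x,1)>0$, and $\lambda_0(X)>0$. Use [LY] for $t\le1$ and (8) below for $t\ge1$.
3. $X$ is the universal cover of a closed manifold whose fundamental group is neither finite nor virtually $\mathbb Z$. Such a group has at least quadratic growth, so one can take $\alpha=1$ [CS].

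Call $f:X\to Y$ *admissible* if it is coarse Lipschitz and there are $V,\kappa>0$ such that
$$\operatorname{vol}f^{-1}(B(y,r))\le Ve^{\kappa r}\qquad\text{for all }y\in Y,\ r>0 .$$
Here vol is outer measure. A map close to an admissible map is admissible. If $Y$ is pinched, the inequality just says that preimages of unit balls have bounded volume. If the Ricci curvature of $X$ is bounded below, Bishop's inequality shows that all quasi-isometric maps are admissible, as are all weakly coarse embeddings into pinched Hadamard manifolds.

**Theorem C.** *Let $X$ satisfy (H), let $Y$ be a pinched Hadamard manifold, and let $f:X\to Y$ be admissible. Then $f$ is close to a harmonic map if and only if $\lambda_0(X)>0$. In that case the harmonic map is unique.*

**Corollary D.** *Let $f:X\to Y$ be a weakly coarse embedding into a pinched Hadamard manifold.*

*(i) If $X$ is any Hadamard manifold, then $f$ is close to a harmonic map if and only if $\lambda_0(X)>0$.*

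*(ii) If $X$ is as in case 3, then $f$ is close to a harmonic map if and only if the fundamental group is non-amenable.*

*In both cases the harmonic map is unique when it exists.*

**Theorem E.** *Let $X$ be as in case 2, and let $Y$ be a proper Gromov hyperbolic CAT(0) space. Then every admissible map $X\to Y$, and in particular every quasi-isometric map, is close to a Lipschitz harmonic map.*

Theorem C contains the theorems of [BH2] and [BH3] quoted above, and Theorem E contains that of [SW]. The source need not be Gromov hyperbolic. For example, Corollary D applies to the universal cover of $T^3\#T^3$, which embeds coarsely in $\mathbb H^4$. The criteria of [T, RS] also apply to maps that are not considered here.

The threshold $\alpha>\frac12$ is sharp. The projection of $S^1\times\mathbb R$ onto a geodesic is harmonic and admissible, although $\lambda_0=0$.

### Method

Section 3 shows that a spectral gap alone makes the image of Brownian motion drift away from every point of the target. This drift inequality is a stopped version of the stability condition of [RS]. Section 4 deduces existence by looking at a point where $d(f,h)$ is maximal. That scheme is due to Benoist and Hulin, building on Markovic; we use Gromov products as in [SW]. For pinched targets, a new convex function replaces the uniform gradient estimate.

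Uniqueness for pinched targets and the necessity of the spectral gap both follow from one logarithmic estimate (Sections 5 and 6). No Gromov–Hausdorff limits are needed. Section 7 proves Theorem A and Corollary D, and Section 8 proves Theorem B.

## 2. Preliminaries

Balls $B(x,r)$ are closed, and $d_y=d(y,\cdot)$. The letters $C,c$ denote positive constants that may change from line to line and do not depend on the points under consideration.

**Gromov products.** Put $(z|q)_y=\frac12(d(y,z)+d(y,q)-d(z,q))$. Then
$$d(q,z)-d(q,y)=d(y,z)-2(z|q)_y,\qquad d(y,z)-d(z,q)\le(z|q)_y\le d(y,z).\tag{1}$$
A space is $\delta$-hyperbolic if $(p|q)_y\ge\min\{(p|z)_y,(z|q)_y\}-\delta$ for all points. Iterating gives
$$(z_0|z_k)_y\ge\min_i\,(z_{i-1}|z_i)_y-\delta\lceil\log_2k\rceil.\tag{2}$$
Hadamard manifolds with $K\le-a^2$ are Gromov hyperbolic.

**Comparison.** On a Hadamard manifold, $\exp_w^{-1}$ is 1-Lipschitz and $\operatorname{Hess}d_y^2(v,v)\ge2|v|^2$. If the manifold is pinched, put $\beta=b\coth b\ge1$. Where $d_y\ge1$ we have
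$$a|v^\perp|^2\le\operatorname{Hess}d_y(v,v)\le\beta|v^\perp|^2,\tag{3}$$
with $v^\perp$ the component of $v$ orthogonal to $\nabla d_y$. For any unit vector $e$ we have $|v^\perp|\le|v-\langle v,e\rangle\nabla d_y|$. Hence
$$\operatorname{Hess}d_y(v,v)\le2\beta\big(|v-\langle v,e\rangle e|^2+|\nabla d_y-e|^2|v|^2\big).\tag{4}$$

**Barycenters.** Let $\mu,\mu'$ be probability measures on a ball of radius $R$ in a proper CAT(0) space. Their barycenters lie in that ball, and
$$d(\operatorname{bar}\mu,\operatorname{bar}\mu')\le4R\|\mu-\mu'\|.\tag{5}$$
This is [BH2, Lemma 2.5], whose proof uses only the CAT(0) inequality.

Consequently every coarse Lipschitz map $f$ from $X$ to such a space is close to a locally Lipschitz map. One takes $x\mapsto\operatorname{bar}\sum_i\chi_i(x)\delta_{f(x_i)}$, where $(\chi_i)$ is a smooth locally finite partition of unity with $\operatorname{supp}\chi_i\subset B(x_i,1)$.

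**Harmonic maps.** For a proper CAT(0) target, harmonic means locally energy minimizing in the sense of [KS]. For a Hadamard manifold this is the classical notion: $h$ is smooth and $\Delta(F\circ h)=\operatorname{tr}\operatorname{Hess}F(dh,dh)$ for smooth $F$. We use three standard facts.

* **(F1)** Let $\Omega$ be a relatively compact open set with smooth boundary in a noncompact manifold. Every Lipschitz map on $\partial\Omega$ has a continuous extension to $\overline\Omega$ that is harmonic in $\Omega$ [KS, Se].
* **(F2)** The distance between two harmonic maps is subharmonic [SY, KS]. In particular $d_y\circ h$ is subharmonic. By (F1) and the maximum principle, a locally Lipschitz map that is a locally uniform limit of harmonic maps is harmonic.
* **(F3)** Suppose that $h$ is harmonic on $B(z,2\eta)$ with image in a ball of radius $D$. Then $d(hz,hz')\le CD\,d(z,z')$ whenever $d(z,z')\le\eta$. The constant depends only on $\eta$, $\dim X$ and a lower Ricci bound on that ball. See [Ch] for smooth targets. For CAT(0) targets, combine [ZZZ, Theorem 1.4] with the Caccioppoli inequality; see also [RS, §2].

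Suppose that $Y$ is a Hadamard manifold with $K_Y\le-a^2$, that $h_0,h_1$ are harmonic, and that $u=d(h_0,h_1)$. Where $u>0$,
$$\Delta u\ge a\tanh(au/2)\,\big(|dh_0^\perp|^2+|dh_1^\perp|^2\big).\tag{6}$$
Here $\perp$ denotes the component orthogonal to the geodesic from $h_0$ to $h_1$. This follows from the second variation formula, as in [SY], together with the elementary inequality
$$\int_0^u(\phi'^2+a^2\phi^2)\ge a\tanh(au/2)\,\big(\phi(0)^2+\phi(u)^2\big),$$
applied to the norm $\phi$ of a normal Jacobi field.

**Brownian motion.** Let $W_t$ be the diffusion on $X$ with generator $\Delta$, started at $x$. Let $\tau_r$ be the first time it is at distance $r$ from $x$. Write $P_t$ for the heat semigroup. We use Dynkin's formula, and the submartingale property of continuous subharmonic functions, for bounded stopping times before which $W$ stays in a compact set.

**Lemma 1.** *Suppose that $X$ satisfies (H) and is the source of an admissible map. Then $W$ does not explode, and*
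$$p_t(x,z)\le C\max(t^{-\nu},t^{-\alpha})\,e^{-d(x,z)^2/(5t)}\qquad(t>0),\tag{7}$$
$$p_t(x,z)\le Ce^{-\lambda_0t}\qquad(t\ge1),\tag{8}$$
$$\mathbb E_x\sup_{t\le k}d(x,W_t)^2\le Ck^2\qquad(k=1,2,\dots).\tag{9}$$

*Proof.* Grigor'yan's theorem [G1, Theorem 1.1] derives (7) from (H) on an arbitrary manifold. It applies because $\min(t^\nu,t^\alpha)$ is increasing and doubling. Inequality (8) needs only a bound on $p_1(x,x)$, since
$$p_t(x,z)=\langle P_{t-1}p_{1/2}(x,\cdot),p_{1/2}(z,\cdot)\rangle\le e^{-\lambda_0(t-1)}\sqrt{p_1(x,x)p_1(z,z)} .$$

Admissibility gives $\operatorname{vol}B(x,r)\le Ce^{Cr}$, which implies non-explosion [G2, Chapter 11]. Summing (7) over annuli gives $\mathbb P_x(d(x,W_t)\ge s)\le Ce^{-s}$ for $t\le1\le s$.

If $\tau_{2s}\le1$, then $W_1$ is at distance at least $s$ from $x$ or from $W_{\tau_{2s}}$. The strong Markov property therefore gives $\mathbb P_x(\tau_{2s}\le1)\le2Ce^{-s}$. This proves (9) for $k=1$. The Markov property and Minkowski's inequality give it for all $k$. ∎

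## 3. A spectral gap forces drift

**Proposition 2.** *Let $X$ satisfy (H) and $\lambda_0(X)>0$. Let $Y$ be a geodesic $\delta$-hyperbolic space, and let $f:X\to Y$ be continuous and admissible. For every $A>0$ there are $T,r$ such that, with $\tau=T\wedge\tau_r$,*
$$\mathbb E_x\,d(q,f(W_\tau))\ge d(q,f(x))+A\qquad\text{for all }x\in X,\ q\in Y.$$

*Proof.* Put $y=f(x)$, $Z_k=f(W_k)$ and $\xi_k=d(Z_k,Z_{k+1})$. By (9),
$$\mathbb E\,\xi_k^2\le C,\qquad\mathbb E\,d(y,Z_k)^2\le Ck^2 .$$
Let $\gamma$ be a geodesic from $y$ to $q$. Fix $\varepsilon\in(0,1]$ with $\kappa\varepsilon\le\lambda_0/2$.

The points of $B(y,k^2)$ within distance $\varepsilon k$ of $\gamma$ are covered by $2k^2+1$ balls of radius $\varepsilon k+1$. Chebyshev's inequality, admissibility and (8) give
$$\mathbb P\big(d(Z_k,\gamma)\le\varepsilon k\big)\le Ck^{-2}+Ck^2e^{-\lambda_0k/2}\le Ck^{-2}.$$
Chebyshev's inequality also gives $\mathbb P(\xi_k\ge\varepsilon k/2)\le Ck^{-2}$. Let $m$ be a large integer and let $T=m^2$. The event
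$$G=\{d(Z_k,\gamma)>\varepsilon k\text{ and }\xi_k<\varepsilon k/2\text{ for all }m\le k\le T\}$$
then satisfies $\mathbb P(G^c)\le C/m$.

Let $w\in\gamma$ be the point with $d(y,w)=(Z_T|q)_y$. Direct computation gives $(y|Z_T)_w=(q|Z_T)_w$. Since $(y|q)_w=0$, hyperbolicity implies $(y|Z_T)_w\le\delta$.

Apply (2), with base point $w$, to the chain $y,Z_m,Z_{m+1},\dots,Z_T$. Some consecutive pair has Gromov product at most $\delta_m:=\delta(2+\log_2T)$. On $G$, (1) gives $(Z_k|Z_{k+1})_w\ge\varepsilon m/2$, which exceeds $\delta_m$ for large $m$. So the pair must be $y,Z_m$. Using (1) again,
$$(Z_T|q)_y-d(y,Z_m)\le(y|Z_m)_w\le\delta_m\quad\text{on }G.$$
It follows that on $G$
$$d(q,Z_T)-d(q,y)=d(y,Z_T)-2(Z_T|q)_y\ge\varepsilon T-2d(y,Z_m)-2\delta_m .$$
On $G^c$ the left side is at least $-d(y,Z_T)$. By Cauchy–Schwarz,
$$\mathbb E\,d(q,Z_T)-d(q,y)\ge\varepsilon m^2(1-C/m)-Cm-2\delta_m-Cm^{3/2}.$$
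Fix $m$ so that this is at least $A+1$.

Finally, let $M=\sup_{t\le T}d(x,W_t)$. For $r\ge1$, (9) gives
$$\mathbb E\,d(f(W_T),f(W_\tau))\le\mathbb E\big[L(2M+1);\,M\ge r\big]\le CT^2/r .$$
This is at most 1 for large $r$. ∎

## 4. Existence

**Proposition 3.** *Let $X$ satisfy (H) and $\lambda_0(X)>0$. Let $Y$ be a proper $\delta$-hyperbolic CAT(0) space, and let $f:X\to Y$ be admissible. Assume one of the following:*

*(I) $Y$ is a pinched Hadamard manifold;*

*(II) the Ricci curvature of $X$ is bounded below.*

*Then $f$ is close to a harmonic map.*

Case (II) could also be deduced from the proof of Proposition 2 and the criterion of [RS]. We prove both cases directly.

*Proof.* We may assume that $f$ is locally Lipschitz. Take $T,r,\tau$ from Proposition 2 with $A=2\delta+1$, and put $R=L(r+1)$.

Exhaust $X$ by relatively compact open sets $\Omega_j$ with smooth boundary. In case (II) we specify them in Step 3. Let $h_j$ be the harmonic map on $\Omega_j$ with boundary values $f$. It suffices to bound $\max d(h_j,f)$ independently of $j$. Indeed, (F3) on compact sets, the Arzelà–Ascoli theorem and (F2) then give a harmonic limit close to $f$.

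Drop the index $j$. Suppose that $\rho=\max d(h,f)$ is large and is attained at $x$. Put $y=f(x)$, $q=h(x)$ and
$$K=\{z\in\overline\Omega\cap B(x,r):d(y,h(z))\ge\rho/2\}.$$
On $\partial\Omega\cap B(x,r)$ we have $d(y,h)\le R<\rho/2$. Thus $K$ is a compact subset of $\Omega$.

Let $\sigma$ be the minimum of $\tau$ and the first time at which $d(y,h(W_t))=\rho/2$. Then $W$ stays in $K$ up to time $\sigma$. Put $\zeta=W_\sigma$ and $D=d(y,h\zeta)$. By the definition of $\rho$ and by (F2),
$$D\le\rho+R,\qquad\mathbb E D\ge\rho.\tag{10}$$
Markov's inequality for $\rho+R-D$ gives $\mathbb P(\sigma<\tau)\le2R/\rho$. We will show that
$$\mathbb P\big((h\zeta|q)_y<R\big)\to0\quad\text{as }\rho\to\infty,\text{ uniformly in }j.\tag{11}$$

**Step 1: (11) bounds $\rho$.** Let $G$ be the event that $\sigma=\tau$ and $(h\zeta|q)_y\ge R$. Since $(f\zeta|h\zeta)_y\le R$, hyperbolicity gives $(f\zeta|q)_y\ge(f\zeta|h\zeta)_y-\delta$ on $G$. By (1), on $G$,
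$$d(q,f(W_\tau))-d(q,y)\le d(h\zeta,f\zeta)-d(h\zeta,y)+2\delta\le\rho-D+2\delta .$$
On $G^c$ the left side is at most $R$, and $R\le\rho-D+2R$. Taking expectations and using Proposition 2 and (10), we obtain
$$2\delta+1\le2\delta+2R\,\mathbb P(G^c).$$
By (11), this is impossible when $\rho$ is large.

**Step 2: proof of (11) in case (I).** Let $m\in[y,q]$ be the point at distance $S=\sqrt\rho$ from $y$. Consider a point $w$ with $d_y(w)\ge\rho/2$. Since $\exp_w^{-1}$ is 1-Lipschitz,
$$|\nabla d_m-\nabla d_y|(w)\le2S/d_y(w)\le4/\sqrt\rho .$$
At such a point, $\operatorname{Hess}d_y^2(v,v)$ is at least $2|v|^2$. By (3) it is also at least $a\rho|v^\perp|^2$. Applying (4) to $d_m$ with $e=\nabla d_y$, we obtain
$$\operatorname{Hess}d_m\le\frac{C_1}\rho\operatorname{Hess}d_y^2\quad\text{on }\{d_y\ge\rho/2\},\qquad C_1=2\beta(a^{-1}+8).$$
Thus $(C_1\rho^{-1}d_y^2-d_m)\circ h$ has nonnegative Laplacian on $K$. Dynkin's formula and (10) give
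$$\mathbb E\,d(m,h\zeta)-(\rho-S)\le C_1\rho^{-1}\,\mathbb E(D^2-\rho^2)\le3C_1R .$$
Hence the nonnegative random variable
$$2S-2(h\zeta|m)_y=S+d(m,h\zeta)-D$$
has expectation at most $3C_1R$. Since $m\in[y,q]$, we have $(h\zeta|q)_y\ge(h\zeta|m)_y$. So the probability in (11) is at most $3C_1R/(2\sqrt\rho-2R)$.

**Step 3: proof of (11) in case (II).** By Laplacian comparison, there is $\Lambda>0$ such that $\Delta d_p\le\Lambda$ weakly on $\{d_p>1\}$ for all $p\in X$. Put
$$\psi(s)=\frac{1-e^{-\Lambda(s-1)}}{1-e^{-\Lambda}} .$$
Then $\psi\circ d_p$ is superharmonic on $\{d_p>1\}$, with $\psi(1)=0$ and $\psi(2)=1$. Fix $\eta\in(0,\frac13)$ with $\psi(1+3\eta)\le\frac14$. Fix $o\in X$, let $F_j=\{d_o\ge j\}$, and choose the exhaustion so that
$$\{d(\cdot,F_j)\ge1+\eta\}\subset\Omega_j\subset\{d(\cdot,F_j)>1\}.$$

Suppose that $z\in\Omega$ is within $1+3\eta$ of a point $p\in F_j$. The maximum principle on $\Omega\cap\{d_p<2\}$ gives
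$$d(f(p),h)\le3L+\rho\,\psi\circ d_p .$$
Therefore $d(fz,hz)\le6L+\rho/4$. On $K$, however, $d(f,h)\ge\rho/2-R$. So for large $\rho$, every $z\in K$ has $d(z,F_j)>1+3\eta$, and hence $B(z,2\eta)\subset\Omega$.

The image of this ball under $h$ lies in $B(fz,2\rho)$. By (F3), there is $s\in(0,\eta]$, independent of $j$ and $\rho$, such that $d(hz,hz')\le\rho/4$ whenever $z\in K$ and $d(z,z')\le s$.

By Bishop–Gromov, $B(x,r)$ is covered by $N$ open balls of radius $s/2$, with $N$ independent of $x$. The path $W_{[0,\sigma]}$ is connected. It therefore contains a chain $x=z_0,\dots,z_k=\zeta$ with $k\le N$ and $d(z_{i-1},z_i)\le s$. By (1), each product $(hz_{i-1}|hz_i)_y$ is at least $\rho/4$. By (2),
$$(q|h\zeta)_y\ge\rho/4-\delta\lceil\log_2N\rceil .$$
So the probability in (11) is zero for large $\rho$. ∎

This proves the existence statement of Theorem C. It also proves Theorem E, where the harmonic map is Lipschitz by (F3).

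## 5. Uniqueness for pinched targets

In this section and the next, $Y$ is a pinched Hadamard manifold.

**Lemma 4.** *Let $\Phi,Q,u$ be smooth near a compact set $K\subset X$. Suppose that on $K$*
$$\Phi\ge0,\qquad\Delta Q\ge0,\qquad\Delta u\ge0,\qquad\Delta\Phi\le C(\Phi\,\Delta Q+\Delta u).$$
*Suppose that $\Phi(x)=0$ and that $W$ stays in $K$ up to a bounded stopping time $\sigma$. Then for every $\varepsilon>0$,*
$$\mathbb E_x\log\Big(1+\frac{\Phi(W_\sigma)}\varepsilon\Big)\le C\operatorname{osc}_KQ+\frac C\varepsilon\big(\mathbb E_xu(W_\sigma)-u(x)\big).$$

*Proof.* On $K$ we have
$$\Delta\log(1+\Phi/\varepsilon)\le\frac{\Delta\Phi}{\Phi+\varepsilon}\le C\Delta Q+\frac C\varepsilon\Delta u .$$
Apply Dynkin's formula. ∎

**Lemma 5.** *For $y,y'\in Y$, define the excess $\mathcal E=d_y+d_{y'}-d(y,y')\ge0$. At any point $w$ at distance at least 2 from $y$ and from $y'$,*
$$d(w,[y,y'])^2\le2d_{y'}\mathcal E,\qquad2\mathcal E\le d_{y'}|\nabla\mathcal E|^2,\qquad|\nabla\mathcal E|^2\le4\beta\mathcal E .$$

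*Proof.* Let $s=d_{y'}/(d_y+d_{y'})$, evaluated at $w$. Let $w'\in[y,y']$ be at distance $s\,d(y,y')$ from $y'$. The CAT(0) inequality gives the first bound:
$$d(w,w')^2\le s(1-s)\big((d_y+d_{y'})^2-d(y,y')^2\big)\le2d_{y'}\mathcal E .$$
The second holds because $\exp_w^{-1}$ is 1-Lipschitz:
$$d(y,y')\ge\langle d_y\nabla d_y-d_{y'}\nabla d_{y'},\nabla d_y\rangle=d_y+d_{y'}\big(1-\tfrac12|\nabla\mathcal E|^2\big).$$
For the third, move from $w$ in the direction $-\nabla\mathcal E$ through the distance $t=|\nabla\mathcal E|/(2\beta)\le1$. By (3),
$$0\le\mathcal E-t|\nabla\mathcal E|+\beta t^2=\mathcal E-|\nabla\mathcal E|^2/(4\beta).\qquad∎$$

**Proof of uniqueness in Theorem C.** Assume $\lambda_0(X)>0$. Let $h_0,h_1$ be harmonic maps close to $f$. Put $u=d(h_0,h_1)$, and suppose that $D=\sup u>0$.

Apply Proposition 2 to $h_0$ with $A=1$, obtaining $T,r,\tau$. Choose $R$ such that $h_0(B(x,r))\subset B(h_0(x),R)$ for all $x$. Let $0<\varepsilon<D/2$, and choose $x$ with $u(x)>D-\varepsilon$. The constants below do not depend on $\varepsilon$ or $x$.

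Let $\gamma$ be the unit speed geodesic with $\gamma(0)=p:=h_0(x)$ and $\gamma(u(x))=h_1(x)$. Put $S=R+D+2$, $y=\gamma(-S)$ and $y'=\gamma(S)$. Let
$$K=\{z\in B(x,r):u(z)\ge D/2\},$$
$$\Phi=2u+d_y\circ h_0-d_y\circ h_1+d_{y'}\circ h_1-d_{y'}\circ h_0 .$$
Then $\Phi$ is smooth near $K$, and $\Phi(x)=0$.

For $z\in K$, let $e(s)$ be the unit tangent of the geodesic from $h_0(z)$ to $h_1(z)$, where $0\le s\le u(z)$. This geodesic stays at distance at least 2 from $y$ and $y'$. Along it,
$$\Phi(z)=\int_0^{u(z)}\phi(s)\,ds,\qquad\phi=\tfrac12|\nabla d_y-e|^2+\tfrac12|\nabla d_{y'}+e|^2 .$$
We have $\phi'=\operatorname{Hess}d_{y'}(e,e)-\operatorname{Hess}d_y(e,e)$, so (4) gives $|\phi'|\le4\beta\phi$. Since $D/2\le u(z)\le D$, Gronwall's inequality yields
$$\phi(s)\le C\Phi(z)\qquad(0\le s\le u(z)).\tag{12}$$

Put $Q=d_p^2\circ h_0+d_p^2\circ h_1$. Then $\Delta Q\ge2(|dh_0|^2+|dh_1|^2)$, and $0\le Q\le2(R+D)^2$ on $K$. Using (F2), then (4) and (12), and then (6), we obtain on $K$
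$$\begin{aligned}\Delta\Phi&\le2\Delta u+\Delta(d_y\circ h_0)+\Delta(d_{y'}\circ h_1)\\&\le2\Delta u+2\beta\big(|dh_0^\perp|^2+|dh_1^\perp|^2\big)+C\Phi\big(|dh_0|^2+|dh_1|^2\big)\\&\le C(\Delta u+\Phi\,\Delta Q).\end{aligned}$$

Let $\sigma$ be the minimum of $\tau$ and the first time at which $u(W_t)=D/2$. Then
$$D-\varepsilon<u(x)\le\mathbb E\,u(W_\sigma)\le D .$$
This gives $\mathbb P(\sigma<\tau)\le2\varepsilon/D$. By Lemma 4, it also gives $\mathbb E\log(1+\Phi(W_\sigma)/\varepsilon)\le C$. So the event
$$G=\{\sigma=\tau,\ \Phi(W_\sigma)\le\sqrt\varepsilon\}$$
has probability tending to 1 as $\varepsilon\to0$.

Let $\mathcal E$ be the excess of $y,y'$. At $h_0(z)$, for $z\in K$, we have $|\nabla\mathcal E|^2\le4\phi(0)$. Lemma 5 and (12) therefore give $\mathcal E(h_0(W_\tau))\le C\sqrt\varepsilon$ on $G$. In all cases $\mathcal E(h_0(W_\tau))\le2R$, because $\mathcal E(p)=0$. Hence $\mathbb E\,\mathcal E(h_0(W_\tau))\to0$ as $\varepsilon\to0$.

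But Proposition 2, applied with $q=y$ and with $q=y'$, gives $\mathbb E\,\mathcal E(h_0(W_\tau))\ge2$. This contradiction shows that $h_0=h_1$. ∎

## 6. Necessity of the spectral gap

Let $X$ satisfy (H), and let $h:X\to Y$ be harmonic and admissible. We show that $\lambda_0(X)>0$. This completes the proof of Theorem C.

**Step 1: the image of Brownian motion leaves every geodesic.** Let $x\in X$, and let $\gamma$ be a unit speed geodesic line with $\gamma(0)=p:=h(x)$. The set $\{d(h,\gamma)\le1\}$ is covered by the sets $h^{-1}(B(\gamma(j),2))$ with $j\in\mathbb Z$. The $j$-th set has volume at most $C$ and lies at distance at least $(|j|-2)/L-1$ from $x$. Summing (7) over $j$ gives
$$\mathbb P_x\big(d(h(W_T),\gamma)\le1\big)\le CT^{1/2-\alpha}\qquad(T\ge1).$$
Fix an integer $T$ for which this is at most $\frac14$. By (9), we can fix $r$ with $\mathbb P_x(\tau_r\le T)\le\frac14$. For $\tau=T\wedge\tau_r$ we then have
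$$\mathbb P_x\big(d(h(W_\tau),\gamma)>1\big)\ge\tfrac12.\tag{13}$$

**Step 2: drift.** Put $R=L(r+1)$, and let $y$ be any point with $d(y,p)\ge R+2$. Choose $y'$ at distance $R+2$ from $p$ such that $p\in[y,y']$. Let $\mathcal E$ be the excess of $y,y'$.

Apply (4) to $d_{y'}$ with $e=-\nabla d_y$. Together with (3) and Lemma 5, this gives on $B(p,R)$
$$\operatorname{Hess}d_{y'}(v,v)\le\frac{2\beta}a\operatorname{Hess}d_y(v,v)+8\beta^2\mathcal E|v|^2 .$$
So Lemma 4 applies on $K=B(x,r)$ to $\Phi=\mathcal E\circ h$, $Q=d_p^2\circ h$ and $u=d_y\circ h$. By (13) and Lemma 5, $\Phi(W_\tau)\ge1/(4R+4)$ with probability at least $\frac12$. Therefore
$$\tfrac12\log\Big(1+\frac1{(4R+4)\varepsilon}\Big)\le CR^2+\frac C\varepsilon\big(\mathbb E_xu(W_\tau)-u(x)\big).$$
Fix $\varepsilon$ so small that the left side exceeds $CR^2+1$. By (F2) and (9), $u(W_t)$ is a submartingale on $[0,T]$. We conclude that there is $c_1>0$, independent of $x$ and $y$, such that
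$$P_Tu(x)-u(x)\ge c_1\qquad\text{whenever }d(y,h(x))\ge R+2.\tag{14}$$

**Step 3: drift implies a gap.** A similar implication is noted in [RS]. Let $\varphi\in C_c^\infty(X)$. Choose $y$ at distance at least $R+2$ from $h(\operatorname{supp}\varphi)$, and put $u=d_y\circ h$. The measure $d\mu=p_T(x,z)\,dx\,dz$ is symmetric, so (14) gives
$$c_1\|\varphi\|_2^2\le\iint\varphi(x)^2(u(z)-u(x))\,d\mu=\tfrac12\iint\big(\varphi(x)^2-\varphi(z)^2\big)(u(z)-u(x))\,d\mu .$$
The spectral theorem and (9) give, respectively,
$$\iint(\varphi(x)-\varphi(z))^2\,d\mu=2\langle\varphi-P_T\varphi,\varphi\rangle\le2T\|\nabla\varphi\|_2^2,$$
$$\iint(\varphi(x)+\varphi(z))^2(u(z)-u(x))^2\,d\mu\le CT^2\|\varphi\|_2^2 .$$
By Cauchy–Schwarz, $\|\varphi\|_2\le C\|\nabla\varphi\|_2$ with $C$ independent of $\varphi$. Thus $\lambda_0(X)>0$. ∎

## 7. Hadamard sources

Let $X$ be a Hadamard manifold of dimension $n$. Volume bounds of the following kind are known for geodesically complete CAT(0) spaces [CaS]. We give a short proof using Kleiner's barycentric simplices.

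**Lemma 6.** *Every weakly coarse embedding of $X$ into a pinched Hadamard manifold $Y$ is admissible.*

*Proof.* A ball of radius $r$ in $Y$ is covered by $Ce^{Cr}$ balls of radius $c_0/2$. The preimage of each of these has diameter at most $C_0$. So it suffices to bound $\operatorname{vol}B(x,C_0)$ uniformly in $x$. The same covering shows that the sphere of radius $3C_0$ about $x$ contains a $C_0$-dense subset $\{p_1,\dots,p_N\}$, with $N$ bounded independently of $x$.

Let $z\in B(x,C_0)$, and let $v$ be a unit vector at $z$. The ray in direction $v$ meets the sphere at distance at least $2C_0$ from $z$. Since $\exp_z^{-1}$ is 1-Lipschitz, some $i$ satisfies $\langle\exp_z^{-1}p_i,v\rangle>0$. As $v$ is arbitrary, $0$ lies in the convex hull of the vectors $\exp_z^{-1}p_i$.

By Carathéodory's theorem, $z$ is then the barycenter of a probability measure carried by at most $n+1$ of the points $p_i$. By (5), $B(x,C_0)$ is covered by $N^{n+1}$ uniformly Lipschitz images of the standard $n$-simplex. This bounds its volume. ∎

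The next lemma is known under bounded geometry [Ca]. We need it without that assumption.

**Lemma 7.** *If $X$ is $\delta$-hyperbolic, then $\lambda_0(X)>0$.*

*Proof.* Fix $o\in X$ and a large number $\ell$. For a unit vector $v$ at $x$, put $z_v=\exp_x(\ell v)$. Call $v$ *bad* if $(z_v|o)_x\ge\ell/4$.

If $v$ and $v'$ are bad, apply (2) with base point $x$ to the chain
$$\exp_x(\ell v/4),\ z_v,\ o,\ z_{v'},\ \exp_x(\ell v'/4).$$
Its endpoints are at distance at most $4\delta$, so $|v-v'|\le16\delta/\ell$. Since $n\ge2$, we can fix $\ell$ so that at every point the bad vectors form at most $\frac16$ of the unit sphere.

By (1), the difference $d_o(z_v)-d_o(x)$ is at least $\ell/2$ when $v$ is not bad, and it is always at least $-\ell$. Its mean over the unit sphere is therefore at least $\ell/4$.

Normalize the Liouville measure on the unit tangent bundle $SX$ so that fibers have mass 1. It is invariant under the geodesic flow and under $v\mapsto-v$. Hence, for $\varphi\in C_c^\infty(X)$,
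$$\frac\ell4\|\varphi\|_2^2\le\frac12\int_{SX}\big(\varphi(x)^2-\varphi(z_v)^2\big)\big(d_o(z_v)-d_o(x)\big)\le\frac{\ell^2}2\int_X|\nabla(\varphi^2)|\le\ell^2\|\varphi\|_2\|\nabla\varphi\|_2 .\qquad∎$$

**Proof of Corollary D.** Part (i) follows from Lemma 6 and Theorem C. In part (ii), $f$ is admissible by Bishop's inequality. Brooks' theorem [Br] says that $\lambda_0(X)>0$ exactly when the fundamental group is non-amenable. Apply Theorem C. ∎

**Proof of Theorem A.** The manifold $X$ embeds quasi-isometrically in $Y$, so it is Gromov hyperbolic [BrH, III.H.1.9]. By Lemma 7, $\lambda_0(X)>0$. If $K_Y$ is bounded below, Corollary D(i) finishes the proof.

Suppose instead that $K_X$ is bounded below. Theorem E gives existence. For uniqueness, let $h_0,h_1$ be harmonic maps close to the given map. By (F3), $|dh_0|$ is bounded. Let $J$ be the product of the $n$ singular values of $dh_0$. We claim that there are $r,c>0$ such that
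$$\int_{B(x,r)}J^2\ge c\qquad\text{for all }x\in X.\tag{15}$$

Let $L$ be a quasi-isometry constant of $h_0$. Write $\exp_x^{-1}=(\ell_1,\dots,\ell_n)$ in an orthonormal basis, and define $\pi:Y\to\mathbb R^n$ by
$$\pi_i(y)=\inf_{z\in X}\big(\ell_i(z)+L\,d(y,h_0(z))\big).$$
Each $\ell_i$ is 1-Lipschitz, so $\ell_i-L\le\pi_i\circ h_0\le\ell_i$. Thus $\pi$ is finite and $L\sqrt n$-Lipschitz, and $\pi\circ h_0\circ\exp_x$ is within $L\sqrt n$ of the identity.

By Brouwer's theorem, $\pi(h_0(B(x,r)))$ contains the unit ball when $r=1+L\sqrt n$. The area formula gives $\int_{B(x,r)}J\ge c$. Cauchy–Schwarz and Bishop's inequality now give (15).

Let $w=d(h_0,h_1)^2$, a bounded smooth function. Where $w>0$, the map $dh_0-dh_0^\perp$ has rank at most one. So the second largest singular value of $dh_0$ is at most $|dh_0^\perp|$, and hence $J\le C|dh_0^\perp|$. By (6),
$$\Delta w\ge cJ^2w .$$
This inequality also holds at the zeros of $w$, which are minima.

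Put $w^*=\sup w$ and $v=w^*-w\ge0$. Since $J$ is bounded, $v-\Delta v\ge cJ^2w^*$. The Cheeger–Yau comparison [CY] gives $p_t(x,z)\ge c$ for $\frac12\le t\le1$ and $d(x,z)\le r$. By Dynkin's formula, Fatou's lemma and (15),
$$v(x)\ge\mathbb E_xv(W_1)+\mathbb E_x\int_0^1(-\Delta v)(W_t)\,dt\ge c\int_{B(x,r)}(v-\Delta v)\ge cw^* .$$
Since $\inf v=0$, it follows that $w^*=0$. Thus $h_0=h_1$. ∎

## 8. The counterexample

Ancona [A] showed that unbounded negative curvature can obstruct the Dirichlet problem at infinity for harmonic functions. Our example likewise uses fast sideways diffusion, here along horospheres.

For a Hadamard surface $(M,g)$, let $\widehat M=M\times(0,\infty)$ with the metric $(g+ds^2)/s^2$. In the coordinate $t=-\log s$, this is the warped product $dt^2+e^{2t}g$. Its sectional curvatures are convex combinations of $-1$ and $-1+s^2K_M$. So $\widehat M$ is a Hadamard manifold with $K\le-1$. The function $-\log s$ is convex on it.

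Over each geodesic of $M$ lies a totally geodesic hyperbolic plane. Hence
$$d\big((m,s),(m',s')\big)=\log\frac{(d_M(m,m')+s+s')^2}{ss'}+O(1).\tag{16}$$

Let $M_0=(\mathbb H^2,g)$. Fix $o\in\mathbb H^2$, and put $r=d(o,\cdot)$ and $\lambda=\sqrt{1+r^2}$. The function $\lambda$ is smooth, convex and 1-Lipschitz, and
$$\Delta_g\lambda=\lambda^{-3}+\frac{r\coth r}\lambda\ge\frac1{\sqrt2}.\tag{17}$$
Let $M_1=(\mathbb H^2,\lambda^2g)$. It is complete. Its curvature $\lambda^{-2}(-1-\Delta_g\log\lambda)$ is nonpositive, since $\Delta_g\log\lambda\ge-|\nabla\lambda|^2/\lambda^2\ge-1$.

Set $X=\widehat M_0$ and $Y=\widehat M_1$. Define a diffeomorphism $f:X\to Y$ by
$$f(m,s)=(m,sw),\qquad w=\lambda(m)+s .$$

**The map $f$ is quasi-isometric.** Take $P=(m,s)$ and $P'=(m',s')$, and use primes for values at $P'$. Let $d_i$ be the distance from $m$ to $m'$ in $M_i$, and let $\bar\lambda=\max(\lambda,\lambda')$. Then $d_0\le2\bar\lambda$, and
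$$d_0\bar\lambda/8\le d_1\le d_0\bar\lambda .$$
The upper bound follows from the convexity of $\lambda$. For the lower bound, traverse any path between $m$ and $m'$ starting from the endpoint where $\lambda=\bar\lambda$. On its initial piece of $g$-length $d_0/4$ we have $\lambda\ge\bar\lambda/2$.

Assume $w\ge w'$. Put $E_0=d_0+s+s'$ and $E_1=d_1+sw+s'w'$. Clearly $E_1\le wE_0$.

For the reverse inequality, note that $d_0^2\le16d_1$, $s^2\le sw$ and $s'^2\le s'w'$. So $E_0^2\le CE_1$. Since $w\le\lambda+E_0$ and $w\le w'+E_0$,
$$wE_0\le d_0\lambda+sw+s'w'+E_0^2\le CE_1 .$$
By (16), it follows that
$$d(fP,fP')=d(P,P')+\log(w/w')+O(1).$$
On $X$ we have $|\nabla\log w|\le\sqrt2\,s/w\le\sqrt2$. Hence $0\le\log(w/w')\le\sqrt2\,d(P,P')$, and $f$ is quasi-isometric.

**No harmonic map is close to $f$.** Suppose that $h$ is one. Then $v=(-\log s)\circ h$ is subharmonic on $X$, and $v+\log s+\log(\lambda+s)$ is bounded.

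For $N\ge5$, put $\theta=\log(s/N)$. There is a constant $C_1$, independent of $N$, such that
$$|v+\log N+\log(\lambda+N)|\le C_1\qquad\text{where }|\theta|\le1.\tag{18}$$
Put $k=2C_1+1$. Define a compact set $U$ and a function $\Psi$ by
$$U=\{|\theta|\le1,\ \lambda+N\le e^{2k}(1+N)\},\qquad\Psi=\tfrac12\log(\lambda+N)-k\theta^2 .$$
The Laplacian of $X$ is $\partial_\theta^2-2\partial_\theta+s^2\Delta_g$. By (17), $\Delta_g\log(\lambda+N)\ge1/(2(\lambda+N))$. So on $U$,
$$\Delta\Psi\ge\frac{e^{-2}N^2}{4e^{2k}(1+N)}-6k .$$
For large $N$ this is positive, and then $v+\Psi$ is subharmonic on $U$.

Put $c_N=-\log N-\frac12\log(1+N)$. By (18), $v+\Psi\ge c_N-C_1$ at the interior point $(o,N)$. On $\partial U$, (18) gives
$$v+\Psi\le c_N-k+C_1<c_N-C_1 .$$
This contradicts the maximum principle and proves Theorem B. ∎
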